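# The Gibbs dynamics of the Maxwell–Klein–Gordon system freezes in the continuum limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the fully coupled Maxwell–Klein–Gordon and Abelian Higgs wave equations in thermal equilibrium, with a gauge-invariant lattice cutoff $N$. We treat both the damped equation with space-time white noise and the Hamiltonian equation with Gibbs data. At fixed charge, in $2+1$ and $3+1$ dimensions, the magnetic field stops moving as $N\to\infty$. Consequently the fields have no time-continuous limit in phase space, even after mass renormalization. In $2+1$ dimensions we find the sharp rate. On the time scale $\log N$, the gauge field of the stochastic Maxwell–Klein–Gordon system converges to a nonlocal parabolic equation. At charge of order $(\log N)^{-1/2}$ it converges to a linearized Vlasov–Maxwell system.

## 1. Introduction

### 1.1 Background

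Bringmann and Rodnianski [BR] proved global well-posedness for a scalar wave in $2+1$ dimensions, driven by white noise, in a random electromagnetic field that does not feel the scalar's current. They identify the fully coupled stochastic Maxwell–Klein–Gordon (MKG) system as the next challenge. They show that the variance of the current of its first Picard iterate diverges logarithmically, and note that this does not decide well-posedness.

The other relevant results are these.

- Gibbs dynamics has been constructed for scalar wave equations in two and three space dimensions [GKOT, BDNY], and for wave maps in one [B].
- MKG is well-posed for small Wiener-randomized data in $4+1$ dimensions [KLS].
- The *parabolic* dynamics of two-dimensional Higgs models has a nontrivial limit [Sh, BC, BCHZ].
- For certain scalar equations with variance blowup, multiplying the randomness by a vanishing constant produces a Gaussian forcing in the limit [H, LLLOT].

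I know of no earlier theorem on the continuum limit of the hyperbolic Gibbs dynamics of an interacting gauge theory in $d\ge2$ space dimensions.

The mechanism established here was predicted in physics, through hard thermal loops [BP, BI] and the damping arguments of [BMS, ASY, A]. The high frequencies form a plasma, and the divergent current fluctuations come with a divergent conductivity.

### 1.2 The model

Let $d\in\{2,3\}$, $\varepsilon=1/N$, $\ell=\log N$ and $\Lambda=(\varepsilon\mathbb Z/\mathbb Z)^d$. Write $\int=\varepsilon^d\sum_\Lambda$ and $\langle f,f'\rangle=\operatorname{Re}\int\bar ff'$, with norm $\|\cdot\|$. Let $\partial$ be the forward gradient, $\operatorname{div}=-\partial^*$ and $\Delta=\operatorname{div}\partial$. By convention $\Delta^{-1}$ annihilates constants.

The configuration $q=(A,\phi)$ consists of a real one-form and a complex scalar, with momenta $p=(E,\Pi)$. Put $B=dA$ and

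$$D_j\phi(x)=\varepsilon^{-1}\big(e^{i\varepsilon gA_j(x)}\phi(x+\varepsilon\mathbf e_j)-\phi(x)\big),\qquad H_A=\sum_jD_j^*D_j,$$

$$U=\tfrac12\|B\|^2+\tfrac12\langle\phi,H_A\phi\rangle+\int V(\phi),\quad V=\tfrac m2|\phi|^2+\tfrac\kappa4|\phi|^4,\quad \mathcal H=U+\tfrac12\|p\|^2.$$

The equation is

$$\dot q=p,\qquad \dot p=-\nabla U(q)-\gamma p+\sqrt{2\gamma}\,\cdot(\text{space-time white noise}).\tag{1}$$

For $\kappa=0$ this is the stochastic MKG system of [BR] in temporal gauge, with white noise in both equations. Mass and friction are added so that an equilibrium exists.

We fix $\gamma,\kappa\ge0$ and $C_0$. The charge $g\in(0,C_0]$ and the bare squared mass $m$ may depend on $N$. We assume $|m|\le C_0\ell$ if $d=2$ and $|m|\le C_0N$ if $d=3$, which are the sizes of the usual counterterms. If $\kappa=0$ we also assume $m\ge1/C_0$.

Gauge transformations act by $A\mapsto A-\partial\varphi$ and $(\phi,\Pi)\mapsto e^{ig\varphi}(\phi,\Pi)$. We choose representatives with $\operatorname{div}A=0$ and $g\bar A\in[-\pi,\pi)^d$, where $\bar A=\int A$. Put

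$$\rho=\operatorname{Im}\bar\phi\Pi,\qquad \vartheta_0=\Delta^{-1}(\operatorname{div}E+g\rho),\qquad Z=(A,E^T,\phi,\Pi,\vartheta_0),$$

where $E^T$ is the divergence-free part of $E$. We consider the global stationary solutions in two ensembles.

- **(S)** $\gamma>0$, with initial law $\mu\propto e^{-\mathcal H}dZ$.
- **(H)** $\gamma=0$, with $\mu\propto e^{-\mathcal H}dZ$ on $\{\vartheta_0=0\}$. This is the Gauss law with a uniform neutralizing background.

Let $s_j(k)=\frac2\varepsilon\sin\frac{\varepsilon k_j}2$, and take Fourier coefficients of one-forms at edge midpoints. For fixed $k\in2\pi\mathbb Z^d\setminus\{0\}$ and a unit vector $\mathbf n\perp s(k)$, the same for $\pm k$, set

$$a_k=\mathbf n\cdot\hat A(k),\qquad \dot a_k=\mathbf n\cdot\hat E(k).$$

These gauge-invariant variables are equivalent to the Fourier coefficients of $B$ and $\partial_tB$.

### 1.3 Results

Throughout, $N$ is large and constants may depend on $k,\gamma,\kappa,C_0$. Statements hold in both ensembles unless specified.

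**Theorem 1 (freezing).**

(i) If $d=2$, then for all $t\ge0$,
$$\mathbb E|a_k(t)-a_k(0)|^2\le C\,\frac{1+t}{g^2\log N}.$$

(ii) If $d=3$ and $g^2N\to\infty$, then $\mathbb E|a_k(t)-a_k(0)|^2\to0$ for every $t$.

**Corollary (ill-posedness).** At fixed charge, no subsequence of $(B,\partial_tB)$ converges in law in $C([0,T];\mathcal D')$, for any $T>0$.

Indeed, a limit would have $\dot a_k\equiv0$, whereas $\dot a_k(0)$ is a standard complex Gaussian for every $N$.

For $d=2$ define
$$\delta_N=\max\big(\mathbb E\|\phi\|^2-\ell/\pi,\ \log\ell\big),$$
which measures a possible Higgs condensate. **For MKG, that is $\kappa=0$, one always has $\delta_N=\log\ell$**, by Lemma 1 below.

**Theorem 2 (slow dynamics).** Let $d=2$, let $g$ be fixed, and put
$$\mathsf D_k=\frac\pi{g^2}\Big(\gamma+\sqrt{\gamma^2+|k|^2}\Big).$$
Let $\mathsf b_k$ be standard complex Brownian motions, independent except that $\mathsf b_{-k}=\bar{\mathsf b}_k$. The following limits hold in finite-dimensional distributions, jointly in $k$.

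(a) If $T_N\to\infty$ and $T_N\delta_N/\ell\to0$, then
$$\sqrt{\ell/T_N}\,\big(a_k(tT_N)-a_k(0)\big)\Longrightarrow\sqrt{2\mathsf D_k}\,\mathsf b_k(t).$$

(b) In (S), with $\kappa=0$ and $m>0$ fixed, $a_k(t\log N)$ converges to the stationary solution of
$$da_k=-\mathsf D_k|k|^2a_k\,dt+\sqrt{2\mathsf D_k}\,d\mathsf b_k .$$

Thus Theorem 1(i) is sharp. In (H), part (a) derives Brownian motion from a deterministic Hamiltonian field equation at fixed coupling.

Write $[w]$ for the average of a function $w(v)$ over $v\in S^1$.

**Theorem 3 (hard thermal loop limit).** Let $d=2$, $g^2\ell\to\pi\beta_0^2>0$ and $\delta_N=o(\ell)$. Every finite family of the $a_k$ converges in law, locally uniformly in time, to the corresponding modes of

$$\begin{aligned}(\partial_t^2+\gamma\partial_t-\Delta)A&=-\beta_0\,\mathcal P[vW]+\sqrt{2\gamma}\,\mathcal P\xi_1,\\ (\partial_t+v\cdot\nabla+\gamma)W&=\beta_0\,v\cdot\partial_tA+\sqrt{2\gamma}\,\xi_2 .\end{aligned}\tag{2}$$

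Here $W=W(t,x,v)$, $\mathcal P$ projects onto mean-zero divergence-free fields, and $A=\mathcal PA$. The noises $\xi_1,\xi_2$ are independent and white. The data $|\nabla|A$, $\partial_tA$, $W$ are independent white noises in their respective spaces.

**Scope.** These are equilibrium results. They do not cover the undamped forced equation with deterministic data as written in [BR], and they do not identify a limit for $\phi$.

The proofs use only fixed-time estimates on the generator. In two dimensions we combine a Nelson-type Gaussian comparison with a normal form in the spirit of Shatah. In three dimensions we use an explicit local current and a Boltzmann–Gibbs argument (cf. [Sp]).

## 2. Preliminaries

Keeping the solution in Coulomb gauge replaces $\dot A=E$ by $\dot A=E^T$. It also adds $ig\vartheta\,(\phi,\Pi)$ to $(\dot\phi,\dot\Pi)$, where
$$\vartheta=\Delta^{-1}\operatorname{div}E=\vartheta_0+\vartheta_1,\qquad\vartheta_1=g(-\Delta)^{-1}\rho.$$
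We have
$$\tfrac12\|E\|^2=\tfrac12\|E^T\|^2+\tfrac12\|\partial\vartheta_0\|^2+g\langle\vartheta_0,\rho\rangle+\mathcal H_C,\qquad \mathcal H_C=\tfrac{g^2}2\langle\rho,(-\Delta)^{-1}\rho\rangle.$$
Hence the generator is $\mathcal L+\gamma S$, where $\mathcal L=\{\cdot,\mathcal H\}$ and $S=\Delta_p-p\cdot\nabla_p$. The canonical pairs are $(A,E^T)$ and $(\phi,\Pi)$, and $\vartheta_0$ Poisson-commutes with everything. We write $\|\cdot\|_\mu$ for the probabilistic $L^2$ norm.

In $d=2$ some of our observables are not invariant under the gauge transformations that shift $g\bar A$ by $2\pi\mathbb Z^2$. We therefore let $g\bar A$ range over a periodic box of $Q^2$ fundamental cells, with $Q=\lceil\ell^{10}\rceil$. This preserves stationarity and the law of gauge-invariant quantities.

The initial cell is uniform and independent of $\int_0^{\ell^2}|\int E|\,dt$, whose mean is $O(\ell^2)$. So the event $\mathcal E$ that the boundary of the box is not reached before time $\ell^2$ has probability $1-O(\ell^{-8})$. **In Sections 3 and 4, time integrals are estimated on $\mathcal E$, for $t\le\ell^2$.** In $d=3$ we take $Q=1$.

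Parts (a) and (c) of the next lemma are the classical diamagnetic and infrared bounds [BFS].

**Lemma 1.**

(a) For a potential $w\ge0$, $|e^{-t(H_A+w)}(x,y)|\le e^{t\Delta}(x,y)$. Hence, for $c>0$, kernels of negative powers of $H_A+w+c$ are dominated by the free ones, and $\det(H_A+c)\ge\det(c-\Delta)$.

(b) Given $q$, the momentum $p$ is a standard Gaussian on a linear subspace, which is the whole space in (S). The law of $q$ is a marginal of $e^{-\tilde U}$, where
$$\tilde U=U+\tfrac12\|\partial\varsigma\|^2+\tfrac{g^2}2\int\varsigma^2|\phi|^2.$$
Here $\varsigma$ is a real mean-zero field in (H), and $\varsigma=0$ in (S).

(c) For mean-zero $f$, $\mathbb Ee^{\langle f,A\rangle}\le e^{\frac12\langle f,(-\Delta)^{-1}f\rangle}$.

*Proof.* Part (a) follows from the random walk expansion.

For (b) in (H), write $e^{-\mathcal H_C}$ as a Gaussian average of $e^{ig\langle\varsigma,\rho\rangle}$ and integrate out $\Pi$.

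For (c), expand the hopping terms and integrate out $\phi$, $\varsigma$ and $\bar A$. The density of $A-\bar A$ relative to the free Maxwell field becomes $\sum_jc_je^{i\langle f_j,A\rangle}$ with $c_j\ge0$. Gaussian integration term by term gives the bound. ∎

**Lemma 2.** If $F$ is smooth and polynomial of bounded degree in $p$, then
$$\Big\|\int_0^t\mathcal LF\Big\|_\mu\lesssim\sqrt{1+t}\,\|F\|_\mu,\qquad\text{and in (S)}\quad\Big\|\int_0^tSF\Big\|_\mu\lesssim\sqrt t\,\|F\|_\mu.$$

*Proof.* We use the forward–backward martingale argument of Lyons and Zheng. The reversed process has generator $-\mathcal L+\gamma S$. Add and subtract the two Itô formulas. Both martingales have variance $2\gamma t\,\mathbb E\|\nabla_pF\|^2\lesssim\gamma t\|F\|_\mu^2$, by the Hermite expansion in $p$. ∎

## 3. The kinetic equation in two dimensions

We assume $g\ge1/\ell$, since otherwise Theorem 1(i) follows from Lemma 1(c). Write $F\prec r$ if $\|F\|_{L^j(\mu)}\le C_j\ell^Cr$ for every $j<\infty$. We use the same notation for numbers.

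### 3.1 Gaussian comparison

Let $\omega=(1-\Delta)^{1/2}$. In estimates we write $\langle\xi\rangle$ for its symbol $\omega(\xi)$. Decompose $\mathcal H=\mathcal H_2+\mathcal H_3+\mathcal H_C+\mathcal U$, where $\mathcal H_3$ is the cubic part and

$$\mathcal H_2=\tfrac12\big(\|\omega A\|^2+\|E^T\|^2+\|\omega\phi\|^2+\|\Pi\|^2+\|\partial\vartheta_0\|^2\big),$$

$$\mathcal U=\tfrac{m-1}2\|\phi\|^2-\tfrac12\|A\|^2+\tfrac\kappa4\int|\phi|^4+\tfrac{g^2}2\sum_j\int A_j^2\operatorname{Re}\bar\phi\,\phi(\cdot+\varepsilon\mathbf e_j)+\mathcal U'.$$

The density and gradient of the Taylor remainder $\mathcal U'$ are bounded by $\varepsilon$ times a polynomial in nearby values of $|A|$ and $|\phi|$.

Let $\mu_0\propto e^{-\mathcal H_2}$, with $L^2$ norm $\|\cdot\|_0$. Its normalized Gaussian modes are:

- *scalar modes* $u_\sigma(\xi)=\frac12(\omega\hat\phi+i\sigma\hat\Pi)(\xi)$, $\sigma=\pm$, which satisfy $\{u_\sigma,\bar u_\sigma\}=-i\sigma\omega$;
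- *photon modes*, the transverse components of $2^{-1/2}(\omega\hat A\pm i\hat E^T)(\nu)$;
- *static modes* $|s(\nu)|\hat\vartheta_0(\nu)$.

Photon and static modes are called gauge modes and are denoted $z(\nu)$. In (H) the static modes vanish, but we still use their coefficients.

With $\nu=\xi-\eta$,

$$\mathcal H_3=\frac g2\sum\bar u_\sigma(\xi)u_{\sigma'}(\eta)\left(\frac{\hat A(\nu)\cdot\nabla\omega^2(\eta+\nu/2)}{\omega(\xi)\omega(\eta)}-\hat\vartheta_0(\nu)\Big(\frac{\sigma'}{\omega(\xi)}+\frac\sigma{\omega(\eta)}\Big)\right).\tag{3}$$

We have $\nabla\omega^2(\eta+\nu/2)=s(\nu)+O(\langle\eta\rangle)=-s(\nu)+O(\langle\xi\rangle)$, and $s(\nu)\cdot\hat A(\nu)=0$. So the coefficient of $z\bar uu$ is at most a constant times

$$\frac1{\langle\nu\rangle\max(\langle\xi\rangle,\langle\eta\rangle)}\ \text{ (photon)},\qquad\frac1{\langle\nu\rangle\min(\langle\xi\rangle,\langle\eta\rangle)}\ \text{ (static)}.\tag{4}$$

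Since $\nabla\omega^2$ is odd, $\mathcal H_3$ lies in the third Wiener chaos. By (4), $\|\mathcal H_3\|_0\prec1$. Similarly $\|\hat\rho(\nu)\|_0\prec1$.

**Lemma 3.** Every polynomial $P(Z)$ of bounded degree satisfies $P\prec\|P\|_0$.

*Proof.* We have $\mathbb E_0|\mathcal H-\mathcal H_2|\prec1$. By Jensen's inequality, $F=d\mu/d\mu_0\le e^{\ell^C}e^{\mathcal H_2-\mathcal H}$. For $\lambda\ge\ell^{C'}$, with $C'$ large, let
$$\mathcal B=\{\|A\|_\infty\le\lambda,\ \|\phi\|^2\le\lambda,\ \mathcal H_C\le\lambda^3\}.$$

We claim $\mu(\mathcal B^c)\lesssim e^{-c\lambda}$. For $A$, use Lemma 1(c). For $\phi$, note that $V\ge2c|\phi|^2-C\ell^2$ and that the $\vartheta_0$-average of $e^{-g\langle\vartheta_0,\rho\rangle-\mathcal H_C}$ is at most one. The determinant inequality then gives $\mathbb Ee^{c\|\phi\|^2}\le e^{\ell^C}$. Finally, given $q$, $\mathcal H_C$ is a nonnegative Gaussian quadratic form with mean at most $C\ell\|\phi\|^2$.

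The identity $2e^{it}-1=e^{2it}-(e^{it}-1)^2$ gives $2H_A-H_0\ge H_{2A}-C\|A\|_\infty^2$. Integrating out $\vartheta_0$ and using the determinant inequality for $2A$, we get $\mathbb E_0[F^21_{\mathcal B}]\le e^{C\lambda^3}$.

If $P$ has degree $r$, hypercontractivity gives $\mu_0(|P|>\lambda^{2r}\|P\|_0)\le e^{-c\lambda^4}$. By Cauchy–Schwarz, this event has $\mu$-probability $O(e^{-c\lambda})$. Integrate in $\lambda$. ∎

In particular,
$$\|\nabla\mathcal U\|\prec1,\qquad\|\nabla\mathcal U'\|\prec\varepsilon,\qquad\hat\vartheta_1(\nu)\prec\langle\nu\rangle^{-2}.\tag{5}$$

### 3.2 The plasma variables

Let $M=\ell^K$, and call a quantity **small** if it is $\prec M^{-1/64}$. The exponents implicit in $\prec$ will not depend on $K$. We fix $K$ so large that all small quantities below are $O(\ell^{-20})$ in $L^2(\mu)$.

Let $0\le\chi\le1$ be supported in $[M,N/M]$, equal to one on $[2M,N/2M]$, and smooth on dyadic scales. Put

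$$\Sigma=\frac1{2\pi}\int\chi(r)\frac{dr}r,\qquad\beta^2=2g^2\Sigma=\frac{g^2}\pi\big(\ell-O(\log\ell)\big),\qquad\theta=\frac{\int\chi^2\,dr/r}{\int\chi\,dr/r}.$$

Then $1-O(1/\ell)\le\theta\le1$.

Fix $k$ and write $a=a_k$. Let $v_\perp$ be the component of $v\in S^1$ orthogonal to $k$, oriented like $\mathbf n$. A function $w$ on $S^1$ is **admissible** if it is odd under reflection across $\mathbb Rk$ and $\|w\|_{C^2}\lesssim\ell^8$.

With $\zeta=\xi+k/2$ and $b(\zeta)=\chi(|\zeta|)w(\zeta/|\zeta|)/|\zeta|$, define

$$X(w)=\sum_{\sigma,\xi}\sigma b(\sigma\zeta)\,\bar u_\sigma(\xi)u_\sigma(\xi+k),\qquad X^\times(w)=\sum_{\sigma,\xi}\frac{b(\zeta)-b(-\zeta)}2\,\bar u_\sigma(\xi)u_{-\sigma}(\xi+k),$$

$$W(w)=\frac{X(w)}{\sqrt{2\Sigma}}+\beta[v_\perp w]\,a,\qquad W^\times(w)=\frac{X^\times(w)}{\sqrt{2\Sigma}}+\beta[v_\perp w]\,a.$$

Since $Su_\sigma=-\frac12(u_\sigma-u_{-\sigma})$ and $k\ne0$,
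$$SW(w)=-W(w)+W^\times(w).\tag{6}$$

Let $X$ be any linear combination of the monomials $\bar u_\sigma(\xi)u_{\sigma'}(\xi+k)$. Define $c_1$, $c_2$ and $\widetilde X$ by
$$\mathbb E_0[X\mathcal H_3\mid z]=c_1a+c_2\hat\vartheta_0(k),\qquad\widetilde X=X+c_1a+c_2\hat\vartheta(k).$$

Compute these coefficients from (3), replacing Riemann sums by integrals. For both $X(w)$ and $X^\times(w)$ we get $c_1=2g\Sigma[v_\perp w]$ up to a small error. The coefficient $c_2$ is small, because $[w]=0$. Thus $W$ and $W^\times$ equal $(2\Sigma)^{-1/2}\widetilde X$ and $(2\Sigma)^{-1/2}\widetilde{X^\times}$ up to small errors.

A **hard vector field** is a linear combination of
$$u_{\sigma'}(\xi+k)\,\partial_{u_\sigma(\xi)}\qquad\text{and}\qquad\bar u_\sigma(\xi)\,\partial_{\bar u_{\sigma'}(\xi+k)},$$
with $\langle\xi\rangle\gtrsim M$ and coefficients $\prec\langle\xi\rangle^{-1}$. Such a field $\mathcal Y$ is divergence-free, so $\mathbb E[F\,\mathcal Y\mathcal H]=\mathbb E[\mathcal YF]$.

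**Lemma 4.** For a hard vector field, $\mathcal Y\mathcal H-\widetilde{\mathcal Y\mathcal H_2}\prec M^{-1}$.

*Proof.* Gaussian integration by parts gives
$$\mathbb E_0[\mathcal Y\mathcal H_3\mid z]=\mathbb E_0[\mathcal H_3\,\mathcal Y\mathcal H_2\mid z].\tag{7}$$
The rest of $\mathcal Y\mathcal H_3$ is $\prec M^{-1}$, by (4) and Lemma 3.

Next, $\mathcal Y\mathcal H_C=g\sum_\nu\hat\vartheta_1(\nu)\,\mathcal Y\hat\rho(-\nu)$. The $\mu_0$-means of the last factors contribute exactly $c_2\hat\vartheta_1(k)$. Their centered parts are $\prec M^{-1}$, and we sum using (5).

Finally, $\|\mathcal Y\phi\|+\|\mathcal Y\bar\phi\|\prec M^{-1}$, so $\mathcal Y\mathcal U\prec M^{-1}$. ∎

The lemma has three consequences.

**Covariances.** In $(2\Sigma)^{-1/2}X(w)$, replace $\bar u_\sigma(\xi)$ by $\partial_{u_\sigma(\xi)}$. This gives a hard field $\mathcal Y_{k,w}$ with
$$W_k(w)=\mathcal Y_{k,w}\mathcal H+\text{small},\qquad\mathcal Y_{k,w}\overline{W_{k'}(w')}=\delta_{kk'}\theta[w\bar w']+\text{small}.\tag{8}$$
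The second identity holds because a centered quadratic form with coefficients $\prec|\zeta|^{-2}1_{|\zeta|\gtrsim M}$ is small. The same statements hold for $W^\times$, with $w$ replaced by its part odd under $v\mapsto-v$. Mixed terms are small. In particular,
$$\|W(w)\|_\mu^2\le[|w|^2]+\text{small}.\tag{9}$$

**Cross terms oscillate.** We can write $X^\times=\{X',\mathcal H_2\}$, where $X'$ has coefficients $\prec|\zeta|^{-2}$. The vector field $\{X',\cdot\}$ is hard, so
$$W^\times(w)=\mathcal L(\text{small})+\text{small}.\tag{10}$$

**Maxwell's equation.** Let
$$\Phi=\partial_{\bar a}\mathcal H=-\mathcal L\dot a,\qquad\mathcal J=\beta\big(W(v_\perp)+W^\times(v_\perp)\big),\qquad R=\Phi-\mathcal J-|s(k)|^2a.$$
Integration by parts gives
$$\mathbb E|\Phi|^2\le|s(k)|^2+g^2\mathbb E\|\phi\|^2,\qquad\mathbb E\Phi\bar a=1,\qquad\mathbb E\Phi\bar{\mathcal J}=\beta^2.$$
By (8), up to small errors, $\mathbb E|\mathcal J|^2=\theta\beta^2$ and $\mathbb E\mathcal J\bar a=0$. Lemma 1(c) gives $\mathbb E|a|^2\le|s(k)|^{-2}$. Expanding the square,
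$$\mathbb E|R|^2\le g^2\mathbb E\|\phi\|^2-\beta^2+\text{small}\lesssim g^2\delta_N.\tag{11}$$

### 3.3 The normal form

**Proposition 5.** For admissible $w$ there is a small cubic polynomial $Y(w)$, linear in $w$, such that
$$\mathcal L\big(W(w)+Y(w)\big)=-W(ik\cdot v\,w)+\beta[v_\perp w]\,\dot a+\text{small}.$$

*Proof.* We have $\{X(w),\mathcal H_2\}=-X(ik\cdot v\,w)$, up to a form with coefficients $\prec(M|\zeta|)^{-1}$. Split $X(w)$ smoothly into $O(\ell)$ pieces with $|\zeta|\sim L$, where $M\lesssim L\lesssim N/M$. For each piece $X$, it suffices to find a small $Y$ with
$$\mathcal L(X+Y)=\widetilde{\{X,\mathcal H_2\}}+\text{small}.$$
We may assume $\|w\|_{C^2}\le1$.

*Step 1: the corrector.* Let
$$\mathcal C=\sum_{\nu+\eta-\xi=k}c\;z(\nu):\!\bar u_\sigma(\xi)u_{\sigma'}(\eta)\!:$$
be the third-chaos part of $\{X,\mathcal H_3\}$. The coefficients $c$ satisfy (4), and one of $\langle\xi\rangle,\langle\eta\rangle$ is comparable to $L$. Moreover,
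$$|c|\lesssim L^{-2}\quad\text{if }\langle\nu\rangle\ll L,\text{ unless $z$ is a photon and }\sigma\ne\sigma'.\tag{12}$$
For $\sigma=\sigma'$, the bracket is a commutator. Its two terms contain the same symbols, smooth at scale $L$, evaluated at points $O(\langle\nu\rangle)$ apart. For static modes with $\sigma\ne\sigma'$, the cancellation is already visible in (3).

The operator $\{\cdot,\mathcal H_2\}$ multiplies each monomial by $i\Omega$, where
$$\Omega=\sigma\omega(\xi)-\sigma'\omega(\eta)+\iota\,\omega(\nu).$$
Here $\iota=\pm1$ for photons and $\iota=0$ for static modes. Put $\Theta=M^{1/4}$ and $\tau=\Theta/L$. Define $Y$ by replacing $c$ in $\mathcal C$ with $y=c/(\tau^{-1}-i\Omega)$. Then
$$\{Y,\mathcal H_2\}=-\mathcal C+\tau^{-1}Y,\qquad|y|\lesssim\frac\Theta{\langle\nu\rangle\langle\xi\rangle\langle\eta\rangle},\qquad\|Y\|_0\prec\frac\Theta L.\tag{13}$$
For static modes with $\max(\langle\xi\rangle,\langle\eta\rangle)\gg L$, the middle bound uses $|\Omega|\gtrsim\max(\langle\xi\rangle,\langle\eta\rangle)$. In all other cases it follows from $|y|\le\tau|c|$.

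Identity (7) also holds for the divergence-free field $\{X,\cdot\}$. With $c_2$ the coefficient belonging to $\{X,\mathcal H_2\}$, the remainder to be estimated is therefore
$$\tau^{-1}Y+\{X+Y,\mathcal U\}+\{Y,\mathcal H_C\}+\{Y,\mathcal H_3\}+\big(\{X,\mathcal H_C\}-c_2\hat\vartheta_1(k)\big).\tag{14}$$

Charge conjugation sends $(\phi,\Pi,z)$ to $(\bar\phi,\bar\Pi,-z)$. It preserves $\mu$, $\mu_0$, the bracket and each part of $\mathcal H$. The functions $X$, $Y$, $\rho$ and (14) are odd under it. **It therefore suffices to bound (14) modulo even functions.**

*Step 2: resonances.* We have
$$\|\tau^{-1}Y\|_0^2\lesssim\sum\frac{|c|^2}{1+\tau^2\Omega^2},\qquad\sum|c|^2\prec1.$$
Terms with $|\Omega|\gtrsim L$ contribute $\prec\Theta^{-2}$. These include static terms with $\langle\xi\rangle\not\sim\langle\eta\rangle$, and the exception in (12).

For the other terms we may assume by symmetry that $\langle\xi\rangle\sim L$. Then $|c|\lesssim(L+\langle\eta\rangle)^{-2}$. The terms with $\langle\eta\rangle\notin[L\Theta^{-1/4},L\Theta^{1/4}]$ contribute $O(\Theta^{-1/2})$.

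In the remaining range,
$$\Omega=\sigma|\xi|-\sigma'|\eta|+\iota|\xi-\eta|+O(L/\Theta).$$
For photons, the main term has modulus $\gtrsim\min(|\xi|,|\eta|)\sin^2\angle(\xi,\eta)$. For static modes it has modulus at least $\big||\xi|-|\eta|\big|$. So, for fixed $\eta$, only a fraction $O(\Theta^{-1/8})$ of the $\xi$ have $|\Omega|\le L\Theta^{-1/2}$. For all other $\xi$, $\tau^2\Omega^2\ge\Theta$. Hence
$$\tau^{-1}Y\prec\Theta^{-1/16}=M^{-1/64}.$$

*Step 3: the potential.* The variables $E^T$ and $\Pi$ are white under $\mu_0$, so $\|\nabla_{E^T,\Pi}Y\|\prec\|Y\|_0$. By (5), $\{Y,\mathcal U\}\prec\Theta/L$. In the same way, $\{X,\mathcal U'\}\prec\varepsilon$.

Expand $\{X,\mathcal U-\mathcal U'\}$ by Wick's theorem. If the factor $\nabla_\Pi X$ is not contracted, the coefficients are $\prec\prod\langle n_i\rangle^{-1}$, with $\sum n_i=k$ and $\langle n_1\rangle\sim L$. Such terms are $\prec L^{-1}$. If it is contracted, the result is a combination of constants, $A_j(x)^2$ and $|\phi(x)|^2$, and is even.

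*Step 4: the quintic term.* Write
$$\{Y,\mathcal H_C\}=g\sum_\nu\hat\vartheta_1(\nu)\{Y,\hat\rho(-\nu)\}.$$
The last bracket is even, so its part linear in the gauge modes alone vanishes. Thus it lies in the third chaos. It is obtained from $Y$ by shifting one scalar frequency $\eta$ to $\eta'=\eta\pm\nu$, with a factor $O(1+\langle\nu\rangle/\langle\eta'\rangle)$. Uniformly in $\eta$,
$$\sum_\nu\langle\nu\rangle^{-2}\big(1+\langle\nu\rangle/\langle\eta'\rangle\big)^2\prec1.$$
Now (5) and Cauchy–Schwarz in $\nu$ give $\{Y,\mathcal H_C\}\prec\|Y\|_0$.

*Step 5: the quartic terms.* Assign frequency $-\xi$ to $\bar u(\xi)$. Each of the last two terms of (14) is a finite sum of expressions $\sum_nP_nQ_n$, where $P_n$ and $Q_n$ are centered quadratic forms. Their frequencies satisfy $n_1+n_2=k-n$ and $n_3+n_4=n$. Their coefficients are at most constants times
$$\frac\Theta{\langle n\rangle\langle n_1\rangle\langle n_2\rangle}\qquad\text{and}\qquad\frac1{\min(\langle n_3\rangle,\langle n_4\rangle)},$$
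respectively, and one of $\langle n\rangle,\langle n_1\rangle,\langle n_2\rangle$ is comparable to $L$.

For $\{Y,\mathcal H_3\}$, the form $P_n$ is the derivative of $Y$ in a mode, and $Q_n$ is the bracket of that mode with $\mathcal H_3$. The bounds follow from (4) and (13). For the last term, $Q_n=\hat\rho(n)$ and $P_n$ is the centered part of $g^2|s(n)|^{-2}\{X,\hat\rho(-n)\}$. The bounds follow from (4) and (12).

The fourth-chaos part has squared norm $\lesssim\sum_n\|P_n\|_0^2\|Q_n\|_0^2\prec\Theta^2L^{-2}$. The mean vanishes because $k\ne0$. A single contraction leaves frequencies $n_1$ and $k-n_1$, with coefficient
$$\lesssim\sum_{n_2}\frac\Theta{\langle n_1+n_2\rangle\langle n_1\rangle\langle n_2\rangle\min(\langle n_1\rangle,\langle n_2\rangle)}\prec\frac\Theta{\langle n_1\rangle^2}.$$
Hence the range $\langle n_1\rangle>L^{1/2}$ contributes $\prec\Theta L^{-1/2}$.

Suppose $\langle n_1\rangle\le L^{1/2}$, so that $\langle n\rangle\sim\langle n_2\rangle\sim L$. By invariance under constant phases, the two remaining modes are both gauge modes or both scalar modes. There are three cases.

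- Both are gauge modes. Their product is even.
- Both are scalar, and one of the modes $n,n_2$ is a photon. The first bound in (4) improves the coefficient to $O(\Theta/(L\langle n_1\rangle))$. The contribution is $\prec\Theta/L$.
- Both are scalar, and only the static vertex of (3) occurs.

In the third case, the vertex containing a low mode of frequency $n_1$ equals $\omega(n_1)^{-1}$ times a factor independent of that mode's sign, up to relative error $O(\langle n_1\rangle/L)$. All other symbols are smooth at scale $L$. The denominator in $Y$ has size $L$ and changes by $O(\langle n_1\rangle)$ when the low mode is omitted. So the coefficient of $\bar u_\sigma(\xi)u_{\sigma'}(\xi+k)$ is
$$\frac{c_0+O(\Theta\langle\xi\rangle/L)}{\omega(\xi)\omega(\xi+k)},$$
where $c_0=O(\Theta)$ does not depend on $\xi,\sigma,\sigma'$. This contribution equals $c_0\widehat{|\phi|^2}(k)$, which is even, plus an error $\prec\Theta L^{-1/2}$.

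Since $\Theta L^{-1/2}\lesssim M^{-1/4}$, the remainder (14) is small. ∎

Let $w_r$ and $\partial_rw_r$ be admissible. Proposition 5, (6), (10) and Itô's formula give the kinetic equation

$$W_t(w_t)-W_0(w_0)=\int_0^t\Big(W_r\big((\partial_r-\gamma-ik\cdot v)w_r\big)+\beta[v_\perp w_r]\,\dot a\Big)dr+\mathcal M_t(w)+O(\ell^{-10}).\tag{15}$$

The error is in $L^2(\mathcal E)$, and $\mathcal M$ is the martingale part of $W_r(w_r)$.

**Lemma 6.** Consider finitely many variables $W_{k,0}(w)$ and $\mathcal M_{k,t}(w)$ with bounded variances. The times $t\le\ell^2$ and the admissible test functions may depend on $N$. These variables are asymptotically jointly Gaussian, with covariances
$$\delta_{kk'}[w\bar w']\qquad\text{and}\qquad2\gamma\,\delta_{kk'}\int_0^{t\wedge t'}[w_r\bar w'_r]\,dr.$$
The martingales are asymptotically independent of the initial data and of the noise driving $E$.

*Proof.* Let $F$ be a real linear combination of the initial variables and their conjugates. By (8), $F=\mathcal Y\mathcal H+o(1)$ and $\mathcal YF=c+o(1)$ for a deterministic $c$. Integration by parts shows that the characteristic function $\psi$ of $F$ satisfies $\psi'(r)=-cr\psi(r)+o(1)$. This gives the first claim.

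As in (8), $\nabla_\Pi W_k(w)\cdot\nabla_\Pi\overline{W_{k'}(w')}=\delta_{kk'}\theta[w\bar w']+\text{small}$. Also $W$ does not depend on $E$. All brackets are thus asymptotically deterministic, and the martingale central limit theorem applies conditionally on the initial data. ∎

## 4. Proofs of the two-dimensional theorems

### Proof of Theorem 1(i)

By Lemma 1(c), $a$ has bounded moments. We may therefore assume $t\le\ell$ and work on $\mathcal E$. Put $T=1+t$.

If $\gamma=0$, take $w=v_\perp T/(1+T^2(k\cdot v)^2)$. Then
$$[v_\perp w]\gtrsim1,\qquad[w^2]\lesssim T,\qquad[(k\cdot v)^2w^2]\lesssim T^{-1}.$$
Now (15) and (9) give $\beta\|a(t)-a(0)\|_\mu\lesssim\sqrt T$.

If $\gamma>0$, take $w=v_\perp$. The function $w'=ik\cdot v\,v_\perp$ is even in $v$, so $W^\times(w')=0$ and $SW(w')=-W(w')$. Proposition 5 becomes
$$\tfrac\beta2\dot a=\mathcal L\big(W(v_\perp)+Y\big)-SW(w')+\text{small}.$$
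Lemma 2 gives the same bound. ∎

### Proof of Theorem 3

Here $\beta\to\beta_0$, and $R\to0$ in $L^2$ by (11). Hence
$$|s(k)|^2a=(\partial_{\bar a}-\mathcal Y_{\mathcal J})\mathcal H+o(1),$$
where $\mathcal Y_{\mathcal J}$ is the hard field associated with $\mathcal J$. The field $\partial_{\bar a}-\mathcal Y_{\mathcal J}$ maps $\bar a$ to $1$. By (8), it maps $\overline{W_{k'}(w)}$ to $o(1)$ for fixed $k',w$. Also, $\dot a(0)$ is an independent standard Gaussian. The argument of Lemma 6 therefore gives the asserted joint initial law.

By (10) and (15), the variables $(a,\dot a,W)$ satisfy the weak form of (2) with errors $o(1)$. In (2), the part of $W$ that is even under reflection across $\mathbb Rk$ decouples.

Test against the solution of the backward adjoint system, a linear ODE with bounded generator on $\mathbb C^2\times C^2(S^1)$. This expresses $a(t)$ as a linear functional of the initial variables, plus a martingale, plus $o(1)$. The same formula holds exactly for (2). Lemma 6 gives convergence of finite-dimensional distributions. Tightness follows because $\dot a(t)$ is a standard Gaussian for every $t$. ∎

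### Proof of Theorem 2

Put
$$\mathsf K(t)=\big[v_\perp^2e^{-(\gamma+ik\cdot v)t}\big]=e^{-\gamma t}\frac{J_1(|k|t)}{|k|t},\qquad\bar{\mathsf K}=\int_0^\infty\mathsf K=\frac1{\gamma+\sqrt{\gamma^2+|k|^2}},$$
where $J_1$ is the Bessel function. Then $|\mathsf K(t)|\lesssim(1+t)^{-3/2}$ and $\beta^2\bar{\mathsf K}/\ell\to1/\mathsf D_k$.

Use (15) with $w_r=v_\perp e^{-(\gamma+ik\cdot v)(t-r)}$:
$$W_t(v_\perp)=\Upsilon(t)+\beta\int_0^t\mathsf K(t-r)\dot a(r)\,dr+O(\ell^{-10}),\qquad\Upsilon(t)=W_0(w_0)+\mathcal M_t(w).$$
The covariances in Lemma 6 assign to $\Upsilon$ the covariance $\mathsf K(|t-t'|)$. Let $\varphi$ be bounded, piecewise continuous and compactly supported in $[0,\infty)$. For $T\to\infty$ with $T\le\ell$, Lemma 6 gives
$$T^{-1/2}\int\varphi(t/T)\Upsilon(t)\,dt\Longrightarrow\sqrt{2\bar{\mathsf K}}\int\varphi\,d\mathsf b_k,\tag{16}$$
jointly in $k$ and $\varphi$.

The time integral of the convolution term is $\beta\int_0^t\mathsf K(r)(a(t-r)-a(0))\,dr$. By Theorem 1(i), this equals
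$$\beta\bar{\mathsf K}\big(a(t)-a(0)\big)+O(\log(2+t)).$$
Maxwell's equation and (10) give
$$\beta\int_0^tW(v_\perp)=-\int_0^t(|k|^2a+R)+O(\sqrt{1+t}).$$
Combining these identities, in $L^2(\mathcal E)$,
$$\beta^2\bar{\mathsf K}\big(a(t)-a(0)\big)=-\beta\int_0^t\Upsilon-\int_0^t(|k|^2a+R)+O\big(\beta\log(2+t)+\sqrt{1+t}\big).\tag{17}$$

For (a), take $t=O(T_N)$ and divide by $\beta\sqrt{T_N}$. By (11), the second integral contributes $O(\sqrt{T_N\delta_N/\ell})=o(1)$. Now (16) proves the claim.

For (b), take $t=O(\ell)$ and divide by $\ell$. Lemma 7 below removes $R$ and identifies the initial law. Since $\gamma>0$, only the martingale contributes to (16), so the limiting noise is independent of the initial data. Solving the resulting linear integral equation and applying (16) proves (b). ∎

**Lemma 7.** Under the assumptions of Theorem 2(b), the $a_k(0)$ converge jointly to the modes of the free Maxwell field. Moreover $\|\int_0^tR\|_\mu=o(\ell)$, uniformly for $t=O(\ell)$.

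*Proof.* Put $G=(H_A+m)^{-1}$ and $\Gamma=\log\det(H_A+m)$. Given $A$, the field $\phi$ is Gaussian with covariance $2G$. For a one-form $f$, let
$$J_f=\partial_fH_A=-ig\sum_j(f_jD_j-D_j^*f_j).$$
If $f$ is smooth, then $\|J_fG^{1/2}\|_{\rm op}\lesssim1$. We extend formulas complex-linearly in $f$, so that $f=\mathbf ne^{-ik\cdot x}$ gives $\partial_f=\partial_{\bar a}$.

*Step 1: $\|G\|_{\rm op}\to0$ in probability.* Let $A'$ be the part of $A$ with frequencies above $N^{1/2}$, and let $c_N=\mathbb E_0|A'|^2\asymp\ell$. By Lemmas 1 and 3, the following hold with probability tending to one:

- $\|A\|_\infty+\|A'\|_\infty\le\ell^C$;
- the Fourier coefficients of $A\cdot A'-c_N$ and $|A'|^2-c_N$ below frequency $2N^{1/100}$ have absolute sum $o(1)$.

On this event, suppose $\|\psi\|=1$ and $\|D\psi\|\le\ell$. Then $\|\partial\psi\|\le\ell^C$ and $D\psi=\partial\psi+igA\psi+O_{L^2}(\varepsilon\ell^C)$. Let $\psi'$ be the part of $\psi$ below frequency $N^{1/100}$, so that $\|\psi-\psi'\|\le\ell^CN^{-1/100}$.

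The function $\operatorname{div}(A'\psi')$ has frequencies $\gtrsim N^{1/2}$. Its norm is at most $\ell^C$, because $\operatorname{div}A'=0$. Hence $\langle\partial\psi,iA'\psi'\rangle=o(1)$, and
$$\langle D\psi,iA'\psi'\rangle=gc_N+o(1),\qquad\|A'\psi'\|^2=c_N+o(1).$$
Thus $\|D\psi\|^2\gtrsim\ell$, which proves the claim.

By Lemma 1(a), $G^{5/4}(x,x)\lesssim1$, with kernels taken relative to $\int$. So $\eta_N:=\sup_xG^{3/2}(x,x)$ is bounded and $\mathbb E\eta_N\to0$. Also $G^2(x,x)\lesssim\eta_N$ and $\operatorname{tr}G\lesssim\ell$.

*Step 2: the static response vanishes.* Let
$$P_{ij}(k)=\mathbb E\,\Gamma''(e^{-ik\cdot x}\mathbf e_i,e^{ik\cdot x}\mathbf e_j),\qquad\Gamma''(f,f')=\operatorname{tr}G\,\partial_f\partial_{f'}H_A-\operatorname{tr}GJ_fGJ_{f'}.$$
The first trace does not depend on $k$. In the second, use
$$J_{e^{ik\cdot x}\mathbf e_j}=e^{ik\cdot x}J_{\mathbf e_j}+O_{\rm op}(1),\qquad e^{-ik\cdot x}Ge^{ik\cdot x}-G=-e^{-ik\cdot x}G[H_A,e^{ik\cdot x}]G,$$
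together with the adjoint of the first identity. The operator $G^{1/2}[H_A,e^{ik\cdot x}]$ is uniformly bounded. Hölder's inequality for Schatten norms gives
$$|P_{ij}(k)-P_{ij}(0)|\lesssim\mathbb E\operatorname{tr}G^{3/2}\to0.$$
Gauge invariance gives $P_{ij}(2\pi\mathbf e_j)=0$, since $e^{2\pi ix_j}\mathbf e_j$ is a gradient. Hence $P(k)\to0$ for every fixed $k$.

The marginal action of $A$ is $\frac12\|B\|^2+\Gamma$. Integrating by parts and using Lemma 1(c), as in (11),
$$\mathbb E|\partial_{\bar a}\Gamma|^2\le\mathbb E\,\partial_a\partial_{\bar a}\Gamma\to0.$$
The argument of Lemma 6 now identifies the law of the $a_k(0)$.

*Step 3: the fluctuating current.* Put $F=\frac12\langle\Pi,GJ_f\phi\rangle$, so that $\|F\|_\mu\lesssim1$. Computing $\mathcal LF$ gives
$$\tfrac12\langle\phi,J_f\phi\rangle=\partial_f\Gamma-\mathcal LF+\tfrac12:\!\langle\Pi,GJ_f\Pi\rangle\!:+\,F',\tag{18}$$
where
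$$F'=\tfrac12\big\langle\Pi,\ G(\partial_EJ_f)\phi-GJ_E\psi\big\rangle,\qquad\psi=GJ_f\phi.$$
Since $E$ and $\Pi$ are independent white noises,
$$\|F'\|_\mu^2\lesssim\mathbb E\Big[\eta_N\big(\|\phi\|^2+\|D\psi\|^2\big)+\sum_j\int(D_jG^2D_j^*)(x,x)|\psi(x)|^2\Big].$$
Given $A$, the mean of $\|\phi\|^2+\|D\psi\|^2$ is $O(\ell)$, and that of $|\psi(x)|^2$ is $O(\eta_N)$. Also $\sum_j\operatorname{tr}D_jG^2D_j^*\le\operatorname{tr}G$. Hence $\|F'\|_\mu^2=o(\ell)$.

Let $G_M=(H_A+m+M^2)^{-1}$, and mark the operators at $A=0$ with a superscript $0$. Lemma 1(a) gives
$$\|(G-G_M)J_f\|_{HS}^2\lesssim\operatorname{tr}(G-G_M)\lesssim\log M.$$
Write $H_A-H_0=\partial^*(D-\partial)+(D-\partial)^*D$, where $\|D-\partial\|_{\rm op}\lesssim\|A\|_\infty$. The resolvent identity and $\operatorname{tr}G_M^2\lesssim M^{-2}$ give
$$\|G_MJ_f-G_M^0J_f^0\|_{HS}\lesssim\|A\|_\infty/M.$$
Inserting the cutoff $\chi$ into the free symbol costs a further $O(\log M)$ in squared norm. So the Wick-ordered term in (18) differs, by a term of variance $O(\log\ell)$, from
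$$g\sum_\xi\chi(|\zeta|)\frac{\zeta_\perp}{|\zeta|^2}\,\overline{\hat\Pi(\xi)}\,\hat\Pi(\xi+k)=\beta\big(W(v_\perp)-W^\times(v_\perp)\big).$$
Consequently,
$$R=\partial_{\bar a}\Gamma-\mathcal LF-2\beta W^\times(v_\perp)+F'',\qquad SF''=-2F'',\qquad\|F''\|_\mu^2=o(\ell).$$
Step 2, Lemma 2 and (10) complete the proof. ∎

## 5. Three dimensions: proof of Theorem 1(ii)

We pass to lattice units. Multiply $q$ by $\varepsilon^{1/2}$, $p$ by $\varepsilon^{3/2}$, and space and time by $N$. Inner products are now plain sums. The charge becomes $\alpha=g\varepsilon^{1/2}$, the friction becomes $\varepsilon\gamma$, and
$$V'(\phi)=\varepsilon(\varepsilon m+\kappa|\phi|^2)\phi,\qquad|\varepsilon m|\le C_0.$$
By hypothesis, $\alpha\to0$ and $\varepsilon/\alpha\to0$. It suffices to show, for real one-forms $f$ with $|f|\lesssim1$ and $|\partial f|\lesssim\varepsilon$, that
$$\Big\|\int_0^{Nt}\langle f,E\rangle\Big\|_\mu=o(N^{5/2}).\tag{19}$$

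### 5.1 The local limit

**Lemma 8.** The values of $A-\bar A$, $\phi$, $E$, $\Pi$, $\varsigma$ have all moments bounded uniformly in $N$. In every subsequential local limit, $\phi=\phi_0+\varphi$, and the following are independent:

- a random constant $\phi_0$;
- a massless complex free field $\varphi$;
- the free Maxwell field $B$;
- the white noise $\Pi$;
- $E$, which is white noise in (S) and transverse white noise in (H).

*Proof.* The three-dimensional lattice Green function is bounded. So Lemma 1 gives all the moment bounds except that of $\phi$ when $\kappa>0$.

For this case we use the Da Prato–Debussche decomposition. Condition on $(A,\varsigma)$ and run the stationary parabolic Langevin equation for $\phi$. Subtract the solution $z$ of the linear equation with operator $H_A+\alpha^2\varsigma^2+\varepsilon$, the same noise, and zero data. By Lemma 1(a), $z$ has bounded moments. The difference $\psi=\phi-z$ satisfies $\langle|\psi|^{2j}\psi,H_A\psi\rangle\ge0$. Therefore
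$$\frac d{dt}\sum|\psi|^{2j+2}\le\varepsilon\sum\Big(-c|\psi|^{2j+4}+C\big(1+|z|^{2j+4}\big)\Big).$$
Take expectations, average over a long time interval, and use translation invariance of the full measure.

Next, pass to the limit in the integration-by-parts formula for $e^{-\tilde U}$. Since $\alpha\bar A=O(\varepsilon)$, all interaction terms vanish. For every finitely supported variation $\delta=(\delta A,\delta\phi)$ with $\operatorname{div}\delta A=0$, and local test functions $\Psi$,
$$\mathbb E\,\partial_\delta\Psi=\mathbb E\big[\Psi\,\langle\delta,-\Delta q\rangle\big].$$
So the variables $\langle\delta,-\Delta q\rangle$ have their free Gaussian law. By the spectral representation of stationary fields, they determine $q$ minus its spatial mean. The identity extends to $\Psi$ depending also on that mean, because $\delta$-derivatives of large spatial averages tend to zero. This gives independence from the mean.

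In (S) the statement about momenta is exact. In (H), $E^T$ is an independent transverse white noise. Given $q$, $\Pi$ has covariance $(1+\mathcal K)^{-1}$, where $\mathcal H_C=\frac12\langle\Pi,\mathcal K\Pi\rangle$. The diagonal entries of $\mathcal K\ge0$ are $O(\alpha^2|\phi(x)|^2)$, and $\mathbb E\|E-E^T\|^2\le\mathbb E\operatorname{tr}\mathcal K\lesssim\alpha^2N^3$. The claim follows. ∎

A **local sum** is $F=\sum_xF_x$, where $F_x$ is a gauge-invariant polynomial in
$$B,\quad E,\quad\phi,\quad\Pi,\quad e^{i\alpha A},\quad\alpha^{-1}(e^{i\alpha B}-1)$$
and their conjugates near $x$. Its range, degree and coefficients are bounded uniformly in $N$. This class is preserved by $\mathcal L$.

If a local sum $F$ is odd in $p$, the Gaussian Poincaré inequality, conditional on $q$, gives
$$\|F\|_\mu^2\le\mathbb E\|\nabla_pF\|^2\lesssim N^3,\qquad\|\mathcal LF\|_\mu^2\le\|F\|_\mu\|\mathcal L^2F\|_\mu\lesssim N^3.\tag{20}$$
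The second bound uses that $\mathcal L$ is antisymmetric and that $\mathcal L^2F$ is odd.

### 5.2 An almost conserved current

Write $H=H_A$, $J=\alpha^{-1}\partial_fH$ and $y=H\phi+V'(\phi)$. The operator $J$ is bounded and self-adjoint, and it connects only nearest neighbours. Define
$$\mathcal X=2\langle y,Jy\rangle+\mathcal L\langle y,J\Pi\rangle.$$

We claim that
$$\|\mathcal X\|_\mu\lesssim N^{3/2}.\tag{21}$$
The second term is covered by (20). For the first, put $r=\alpha^2\varsigma^2\phi$ and $\mathcal Y=J(y-r)$. Then
$$\langle y,Jy\rangle=\langle\nabla_\phi\tilde U,\mathcal Y\rangle+\langle r,Jr\rangle,\qquad\|\langle r,Jr\rangle\|_\mu\lesssim\alpha^4N^3\lesssim N.$$
The field $\mathcal Y$ is divergence-free in $\phi$. Indeed, $J$ has zero diagonal, and $\operatorname{tr}JH=0$ because $\operatorname{tr}H^2$ does not depend on $A$. Two integrations by parts give
$$\mathbb E\langle\nabla_\phi\tilde U,\mathcal Y\rangle^2=\mathbb E\big[\nabla_\phi^2\tilde U(\mathcal Y,\mathcal Y)+\operatorname{tr}(\nabla_\phi\mathcal Y)^2\big]\lesssim N^3.$$
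This proves (21).

Now compute in temporal gauge, with dots denoting $\mathcal L$. We have $\dot\Pi=-y$ and $\dot y=H\Pi+\dot H\phi+V''\Pi$. Hence
$$\mathcal X=\langle y,Jy\rangle+\langle H\Pi,J\Pi\rangle+\alpha F_1,\qquad\alpha F_1=\langle\dot H\phi+V''\Pi,J\Pi\rangle+\langle y,\dot J\Pi\rangle,$$

$$\begin{aligned}\mathcal L\mathcal X={}&\langle\Pi,[H,J]y\rangle+2\langle\dot H\phi+V''\Pi,Jy\rangle+\langle y,\dot Jy\rangle\\&+\langle\dot H\Pi,J\Pi\rangle+\langle H\Pi,\dot J\Pi\rangle+\alpha\mathcal LF_1.\end{aligned}\tag{22}$$

The entries of $\dot H$ and $\dot J$ are $O(\alpha|E|)$. Covariant shifts commute up to a plaquette phase, so the entries of $[H,J]$ are $O(\alpha|B|+\varepsilon)$. Therefore
$$\mathcal C=\alpha^{-1}\mathcal L\mathcal X-4\langle f,E\rangle$$
is a local sum, odd in $p$.

### 5.3 Time averaging

**Lemma 9.** Let $\mathcal C_n=(1+\mathcal L^2/108)^n\mathcal C$. Then
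$$\lim_{n\to\infty}\limsup_{N\to\infty}N^{-3}\|\mathcal C_n\|_\mu^2=0.$$

*Proof.* By (20), it suffices to bound $\nabla_{p(x)}\mathcal C_n$ in $L^2$, uniformly in $x$. For fixed $n$ this is a local function. By Lemma 8, at a cost $o(1)$ we may freeze $f$ at $f(x)$, send $\alpha$ and $\varepsilon/\alpha$ to zero, and pass to a local limit. Then $\mathcal L$ becomes the generator $\mathcal L_0$ of the free lattice wave and Maxwell equations, and $\mathcal C$ becomes a formal translation-invariant sum.

Each surviving term of (22) is linear in $(E,B)$ and quadratic in the scalar fields. It contains at most one factor $\phi$ other than through $y=-\Delta\varphi$. Substitute $\phi=\phi_0+\varphi$ and Wick-order in $(\varphi,\Pi)$. Both operations commute with $\mathcal L_0$. Three kinds of terms result.

*Contractions.* The commutator term and $F_1$ have none, since they pair $\Pi$ with $\phi$ or $y$. The others give a translation-invariant linear sum in $E$, which is determined by its value on constant $E$.

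Let $h(\xi)=\sum_j2(1-\cos\xi_j)$. The symbols of $J$, $\dot H/\alpha$ and $\dot J/\alpha$ are $f\cdot\nabla h$, $E\cdot\nabla h$ and $\nabla^2h(E,f)$. The spectral densities of $\Pi$ and $\varphi$ are $2$ and $2/h$. Integrating by parts, the contraction per site is
$$2\int_{[-\pi,\pi]^3}\Big(3(E\cdot\nabla h)(f\cdot\nabla h)+2h\,\nabla^2h(E,f)\Big)\frac{d\xi}{(2\pi)^3}=4E\cdot f.$$
This cancels the subtracted term exactly.

*Terms containing $\phi_0$.* These arise only through $\dot H\phi_0=-i\alpha(\operatorname{div}E)\phi_0$. Since $\mathcal L_0\operatorname{div}E=0$, their free frequencies are $\Omega=\pm\sqrt{h(\xi)}$.

*Wick-ordered cubic terms.* Their free frequencies are
$$\Omega=\pm\sqrt{h(\xi)}\pm\sqrt{h(\eta)}+\iota\sqrt{h(\xi-\eta)},\qquad\iota\in\{0,\pm1\}.$$
The three square roots are the side lengths of the triangle in $\mathbb C^3$ with vertices $(1,1,1)$, $(e^{i\xi_j})_j$ and $(e^{i\eta_j})_j$. These points lie on a sphere, so the triangle degenerates only if two of them coincide. Also $h(\xi)=h(\eta)$ only on a null set.

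In the last two cases, therefore, $0<\Omega^2\le108$ almost everywhere. Take the gradient in $p(0)$ and expand in normalized Gaussian modes. Each kernel is a finite sum of terms $(1-\Omega^2/108)^n\mathsf k$, where
$$|\mathsf k|\lesssim1+h(\xi)^{-1/2}+h(\eta)^{-1/2}.$$
This bound is square integrable in three dimensions. Dominated convergence proves the lemma. The convergence is uniform over the local limits, because they enter only through the bounded quantity $\mathbb E|\phi_0|^2$. ∎

To finish, write $\mathcal C-\mathcal C_n=\mathcal L^2F_{(n)}$, where $F_{(n)}$ is an odd local sum. Then
$$4\langle f,E\rangle=\mathcal L\big(\alpha^{-1}\mathcal X-\mathcal LF_{(n)}\big)-\mathcal C_n.$$
Apply Lemma 2 in the rescaled time, together with (20) and (21):
$$N^{-5/2}\Big\|\int_0^{Nt}\langle f,E\rangle\Big\|_\mu\le C_{n,t}\,\frac\varepsilon\alpha+t\,N^{-3/2}\|\mathcal C_n\|_\mu.$$
Let $N\to\infty$ and then $n\to\infty$. This proves (19), and with it Theorem 1(ii). ∎
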